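\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\A}{{\bf a}}
\newcommand{\pt}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title[Hirzebruch-Kummer coverings]{Negatively curved K\"ahler metrics on Hirzebruch-Kummer coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

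\begin{document}

\begin{abstract}
We show that the Hirzebruch-Kummer covering of exponent $n$ of the complete quadrangle has a K\"ahler metric of negative sectional curvature if and only if $n\geq 4$. This answers a question of Bauer and Catanese.
\end{abstract}

\maketitle

\section{Introduction}

Few compact K\"ahler manifolds of negative sectional curvature are known. In dimension at least two, quotients of the ball were the only ones until Mostow and Siu \cite{MS} constructed their surfaces. Zheng extended the method to coverings of ball quotients branched along smooth totally geodesic divisors \cite{Z1} and, for surfaces, to normal crossings \cite{Z2}. Deraux \cite{De} found a threefold, and Stover and Toledo \cite{StT} found examples in all dimensions. Guenancia and Hamenst\"adt \cite{GH} showed that on some of the latter even the K\"ahler-Einstein metric is negatively curved. In all these cases the universal covering has a ramified holomorphic map to the ball, so that the ball metric pulls back to a metric whose cone angles are integer multiples of $2\pi$.

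Let $\mathcal C$ be an arrangement of lines $l_0=0,\ldots,l_k=0$ in $\PP^2$, and blow up all points which lie on three or more lines. The Hirzebruch-Kummer covering $HK_{\mathcal C}(n)$ is the normalization of this surface in the field generated by the $n$-th roots of the functions $l_j/l_0$. The basic example is the complete quadrangle $CQ$, which consists of the six lines joining four general points. Hirzebruch \cite{Hi} showed that $HK_{CQ}(5)$ is a ball quotient. Bauer and Catanese \cite{BC} proved that $HK_{CQ}(n)$ is infinitesimally rigid for all $n\geq4$. They asked for which rigid arrangements the coverings of large exponent are aspherical, carry a K\"ahler metric of negative sectional curvature, or have only rigid finite unramified coverings \cite[Question~1.6]{BC}. For the complete quadrangle they note that Zheng's work gives these properties when $5$ divides $n$, and that all other $n\geq4$ are open. They ask in particular whether $HK_{CQ}(n)$ is aspherical for $n\geq5$, or even for $n\geq4$ \cite[Question~1.7]{BC}. Asphericity for large $n$ was addressed by Panov \cite{Pa} with polyhedral metrics.

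We settle these questions for the complete quadrangle. For every $n\geq4$ the surface $HK_{CQ}(n)$ has a K\"ahler metric whose curvature is very strongly negative in the sense of Siu, and the bound on $n$ is sharp (Theorem~\ref{th:main}). Consequently it is aspherical, its universal covering is Stein, and all its finite unramified coverings are rigid. The same holds for the Ceva arrangements with $n\geq5$ and for the Hesse arrangement with $n\geq3$. We do not classify all arrangements with this property.

Our starting point is the idea of Schumacher and Trapani \cite{ST} that conical metrics on punctured Riemann surfaces induce negatively curved K\"ahler metrics of Weil-Petersson type on the moduli space, which depend on real weights. The blown up plane of the complete quadrangle is the moduli space $\ol{\mathcal M}_{0,5}$. We use weights $a_j$ on the border of the range of \cite{ST}, where the conical metrics become flat. There the Weil-Petersson metric is the complex hyperbolic metric of Deligne-Mostow \cite{DM} and Thurston \cite{Th}. It is itself conical, with angles $2\pi(1-a_i-a_j)$ along the boundary. For equal weights it lifts to $HK_{CQ}(n)$ with cone angle $2\pi n/5$.

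The main step is to remove cone singularities of non-integral angle while keeping the metric K\"ahler and negatively curved. We do this with one explicit potential, whose curvature tensor can be written in closed form. It handles all angles larger than $2\pi$, in any dimension and with any number of branches crossing. For $n=4$ the angle is smaller than $2\pi$, so that positive curvature is concentrated on the branch curves, and the usual comparison arguments for branched coverings (cf.\ \cite{CD}) do not even give asphericity. This curvature has to be spread over collars of definite size. An arithmetic argument shows that the collars are just wide enough. The same method gives examples in all dimensions which are branched quotients, rather than branched coverings, of compact ball quotients (Theorem~\ref{th:quot}).

Smoothing a cone angle within a collar goes back, in real hyperbolic geometry, to Gromov and Thurston \cite{GT}. A related K\"ahler construction for cusps is due to Hummel and Schroeder \cite{HS}. Our potential is locally that of a K\"ahler quotient, as in the K\"ahler cuts of Burns, Guillemin and Lerman \cite{BGL}, and we compute its curvature in the moment coordinates of Guillemin \cite{Gu} and Abreu \cite{Ab}.

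\section{Conical ball metrics}\label{se:conic}

We write K\"ahler forms as $\omega=\frac{\sqrt{-1}}2\sum g_{i\ol\jmath}\,dz_i\wedge d\ol z_j$, and call $\varphi$ a potential if $g_{i\ol\jmath}=\pt_i\pt_{\ol\jmath}\varphi$. The curvature tensor is $R_{i\ol\jmath k\ol l}=-\sum_m g_{m\ol\jmath}\,\pt_{\ol l}\Gamma^m_{ik}$. Following Siu \cite{Si} it is called \emph{very strongly negative} if
\[
Q(\xi)=-\sum R_{i\ol\jmath k\ol l}\,\xi^{i\ol\jmath}\xi^{k\ol l}>0
\]
for all hermitian matrices $\xi\neq0$. Equivalently, the cotangent bundle is Nakano positive. Taking $\xi^{i\ol\jmath}=\sqrt{-1}(u^i\ol{v^j}-v^i\ol{u^j})$ one sees that this implies negative sectional curvature.

The unit ball $\B^N$ carries the metric with potential $-\log(1-|w|^2)$. We have
\begin{equation}\label{eq:dist}
\sinh^2\dist(w,\{w_j=0\})=\frac{|w_j|^2}{1-|w|^2}.
\end{equation}
If $\B^N$ is viewed as the set of negative lines for a hermitian form of signature $(N,1)$, its totally geodesic complex hyperplanes are the orthogonal complements of positive vectors. For two such vectors $v_1,v_2$, with orthogonal projections $P_1,P_2$ onto the lines they span, we set
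\begin{equation}\label{eq:t}
t=\tr(P_1P_2)=\frac{|\langle v_1,v_2\rangle|^2}{\langle v_1,v_1\rangle\langle v_2,v_2\rangle}.
\end{equation}
The hyperplanes meet orthogonally if $t=0$. If $t>1$, their distance $d$ is given by $\cosh^2d=t$.

Let $X$ be a compact complex manifold of dimension $N$, and let $D=D_1+\ldots+D_L$ be a divisor with normal crossings. The $D_i$ are smooth, but need not be connected. We fix real numbers $\beta_i>0$ and a K\"ahler form $\omega$ on $X\setminus D$.

\begin{definition}
An adapted chart consists of an open set $U\subset X$ with holomorphic coordinates $z_1,\ldots,z_N$ and a set $I\subset\{1,\ldots,L\}$, which we identify with a subset of $\{1,\ldots,N\}$, such that:
\begin{itemize}
\item[(i)] $D_j\cap U=\{z_j=0\}$ for $j\in I$, and the other $D_i$ do not meet $U$;
\item[(ii)] with $|w_j|=|z_j|^{\beta_j}$ for $j\in I$ and $|w_j|=|z_j|$ otherwise, we have $|w|<1$, and $-\log(1-|w|^2)$ is a potential of $\omega$ on $U\setminus D$.
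\end{itemize}
If adapted charts cover $X$, we call $\omega$ a conical ball metric with angles $2\pi\beta_i$.
\end{definition}

The coordinates need not be centered at a point of $U$, and the sets in (i) may be empty.

\begin{definition}
A conical ball metric has collars of size $S>0$ if there are continuous functions $r_i:X\to[0,\infty)$ with zero sets $D_i$ such that every $p\in X$ lies in an adapted chart with
\[
r_j=\frac{|w_j|^2}{1-|w|^2}\ \text{ on $U$ for } j\in I,\qquad r_i(p)\geq S\ \text{ for } i\notin I.
\]
\end{definition}

By a \emph{covering with orders} $n_i$ we mean a finite surjective holomorphic map of manifolds $X'\to X$ which, in suitable local coordinates, raises the equations of the $D_i$ to the powers $n_i$ and leaves the other coordinates unchanged.

\begin{lemma}\label{le:cover}
A conical ball metric has collars of some positive size. Its pull-back under a covering with orders $n_i$ is a conical ball metric with angles $2\pi n_i\beta_i$ and collars of the same size.
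\end{lemma}

\begin{proof}
Let $r_i=\sinh^2\dist(\,\cdot\,,D_i)$ for the length metric defined by $\omega$. Given $p$, take an adapted chart for which $I$ is the set of divisors through $p$. For $j\in I$ the function $\operatorname{arsinh}(|w_j|/\sqrt{1-|w|^2})$ has a gradient of length one by \eqref{eq:dist}. Along its gradient lines only $|z_j|$ varies, so near $p$ they run into $D_j$ within the chart. Hence this function equals $\dist(\,\cdot\,,D_j)$ near $p$. The other $r_i$ have a positive lower bound near $p$, and the first claim follows by compactness.

For the second claim we pull back the $r_i$ and replace $z_j$ by an $n_j$-th root for $j\in I$.
\end{proof}

Large collars will come from groups containing complex reflections.

\begin{lemma}\label{le:mirror}
Let $\Lambda$ be a cocompact discrete group of automorphisms of $\B^N$, and let $\mathcal H_1,\ldots,\mathcal H_L$ be disjoint, locally finite, $\Lambda$-invariant families of hyperplanes, called mirrors. Assume that
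\begin{itemize}
\item[(i)] the stabilizer of any point is generated by the reflections of order $m$ in the mirrors through this point;
\item[(ii)] two distinct mirrors either have distance at least $d>0$, or belong to different families and meet orthogonally.
\end{itemize}
Then $\Lambda\backslash\B^N$ is a manifold, and the induced metric is a conical ball metric with angles $2\pi/m$ and collars of size $(\cosh d-1)/2$.
\end{lemma}

\begin{proof}
Let $r_i$ be the square of the hyperbolic sine of the distance to the union of the mirrors in $\mathcal H_i$. By (ii), the mirrors at distance less than $d/2$ from a given point are mutually orthogonal and belong to different families. So we may take them to be coordinate hyperplanes $w_j=0$, $j\in I$. By (i), the functions $w_j^m$ for $j\in I$ and $w_j$ for $j\notin I$ are local coordinates on the quotient. The claim follows from \eqref{eq:dist} and $\sinh^2(d/2)=(\cosh d-1)/2$.
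\end{proof}

\section{The Weil-Petersson metric for five weighted points}\label{se:wp}

Let $Y=\ol{\mathcal M}_{0,5}$. Its boundary consists of ten smooth rational curves $D_{ij}$, on which the points $p_i$ and $p_j$ have come together. Each of them meets three others. Setting
\[
(p_1,\ldots,p_5)=(u_1,u_2,u_3,0,\infty)
\]
identifies $Y$ with the plane blown up at the three coordinate points and at $(1:1:1)$. For $i,j\leq3$ the curves $D_{ij}$ and $D_{i4}$ are the lines $u_i=u_j$ and $u_i=0$ of the complete quadrangle. The curves $D_{i5}$ lie over the coordinate points, and $D_{45}$ lies over $(1:1:1)$. The map $HK_{CQ}(n)\to Y$ is a Galois covering with order $n$ along all ten curves \cite{Hi}.

We call real weights $\A=(a_1,\ldots,a_5)$ \emph{admissible} if
\[
a_j>0,\qquad \sum a_j=2,\qquad a_i+a_j<1\ \text{ for } i\neq j.
\]
In a coordinate for which all $p_j$ are finite, let $\sigma_\A=\prod(z-p_j)^{-a_j}dz$. Then $|\sigma_\A|^2$ is a flat metric on the sphere with cone angles $2\pi(1-a_j)$. The class of $\sigma_\A$ in the cohomology of the corresponding unitary local system defines a multivalued period map from $\mathcal M_{0,5}$ to $\B^2$. We denote the pull-back of the ball metric by $\omega_\A$. We will use the following results of Deligne and Mostow \cite[\S\S3, 9--11]{DM} (cf.\ also \cite{Th}).

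\begin{theorem}[Deligne-Mostow]\label{th:dm}
Let $\A$ be admissible and $\beta_{ij}=1-a_i-a_j$.
\begin{itemize}
\item[(i)] The period map is locally biholomorphic on $\mathcal M_{0,5}$. Up to an automorphism of the ball, it is given in suitable coordinates by $(z_1^{\beta_{ij}},z_2)$ near a point lying only on $D_{ij}$, and by $(z_1^{\beta_{ij}},z_2^{\beta_{kl}})$ near $D_{ij}\cap D_{kl}$. Thus $\omega_\A$ is a conical ball metric on $Y$ with angles $2\pi\beta_{ij}$.
\item[(ii)] If all $a_j=2/5$, the monodromy group $\Lambda$ is discrete and the period map identifies $Y$ with $\Lambda\backslash\B^2$. The local monodromies around the $D_{ij}$ and their conjugates are reflections of order $5$. Their mirrors form the preimage of the boundary, and every stabilizer is generated by such reflections.
\end{itemize}
\end{theorem}

\begin{remark}
Let $g_\A$ be the multiple of $|\sigma_\A|^2$ of area one. Up to a constant factor, the squared norm induced by $\omega_\A$ on a quadratic differential $\phi$ with at most simple poles at the $p_j$ is $\int|\phi|^2/g_\A$. This is the inner product of \cite[Definition~3.1]{ST} for $\deg(K+\A)=0$.
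\end{remark}

In fact, the derivative of the period map in the direction of a Beltrami differential $\mu$ is the $(0,1)$-class of $\mu\sigma_\A$. The dual space consists of the square integrable holomorphic forms $\phi/\sigma_\A$, and the pairing is $\int\mu\phi$. The remark is not needed for the proofs below.

We now determine the collars for equal weights. Let $\zeta=e^{2\pi\sqrt{-1}/5}$ and $\nu=(1+\sqrt5)/2$. The Galois conjugate of $t\in\Q(\sqrt5)$ is denoted by $t'$.

\begin{proposition}\label{pr:collar}
For $\A=(2/5,\ldots,2/5)$ the metric $\omega_\A$ has collars of size $(\sqrt5-1)/4$.
\end{proposition}

\begin{proof}
Let $C$ be the curve $y^5=\prod(z-p_j)$. Then $V=H^1(C,\Z)$ is a $\Z[\zeta]$-module of rank three, on which the braid group acts linearly. The holomorphic forms on $C$ are spanned by the $z^ldz/y^k$ with $0\leq l\leq k-2$ and $k\leq 4$. So the invariant hermitian form is indefinite on the eigenspace containing $\sigma_\A=dz/y^2$, which defines our ball, and it is definite on the eigenspace containing $dz/y^4$. These eigenspaces are the complexifications of $V$ at the two complex places of $\Q(\zeta)$.

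A half twist $T$ of two points acts as a complex reflection with nontrivial eigenvalue $-q$, where $q$ is a primitive fifth root of unity \cite[\S4]{Mc}. Every mirror is the fixed set in the ball of the square of a half twist. As $1+q$ is a unit,
\[
P=(1-T)/(1+q)
\]
is an endomorphism of $V$. At both places it is an orthogonal projection of rank one, and at the first place its kernel defines the mirror.

Consider two distinct mirrors. The number $t=\tr(P_1P_2)$ lies in $\Z[\zeta]\cap\R=\Z[\nu]$. Formula \eqref{eq:t} at the two places shows that $t\geq0$ and $0\leq t'<1$. If $t=0$, the mirrors meet orthogonally. In this case they lie over different curves $D_{ij}$, since these are smooth.

If $t\neq0$, then $tt'$ is a positive integer, so that $t>1>t'>0$. Now $t-t'\in\sqrt5\,\Z$ gives $t-t'\geq\sqrt5$. The integer $t+t'$ is larger than this, hence at least $3$. Therefore $t\geq(3+\sqrt5)/2=\nu^2$, and Lemma~\ref{le:mirror} applies with $\cosh d=\nu$.
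\end{proof}

\section{Removal of the cone singularities}\label{se:smooth}

\begin{definition}
A profile for $\beta>0$ of width $S_0>0$ is a $C^\infty$ function $\theta$ on an interval $[\eps,\infty)$, with $\eps<S_0$, which is positive on $(\eps,\infty)$ and satisfies
\[
\theta(\eps)=0,\qquad\theta'(\eps)=1/\beta,\qquad\theta(x)=x\ \text{ for } x\geq S_0.
\]
\end{definition}

The number $\eps$ may have either sign. The \emph{trivial} profile is $\theta(x)=x$, with $\beta=1$ and $\eps=0$. A profile determines an increasing diffeomorphism $M:(0,\infty)\to(\eps,\infty)$ and a function $f$ on $(0,\infty)$ by
\[
sM'(s)=\theta(M(s)),\qquad sf'(s)=M(s),\qquad M(s)=f(s)=s\ \text{ for } s\geq S_0.
\]
The difference $1/\theta(x)-\beta/(x-\eps)$ is smooth up to $x=\eps$. So for $x=M(s)$ the quantity $s^{1/\beta}$ is the product of $x-\eps$ and a smooth positive function of $x$. It follows that
\begin{equation}\label{eq:f}
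f(s)=\eps\log s+k(s^{1/\beta}),\qquad k\in C^\infty([0,\infty)),\quad k'(0)>0.
\end{equation}
We set $M(0)=\eps$.

Let $\omega$ be a conical ball metric on $(X,D)$ with collars of size $S$, and let $\theta_i$ be a profile for $\beta_i$ of width $S_0$. We assume that for some $\eta\geq0$ and all $i$
\begin{equation}\label{eq:eta}
x-\theta_i(x)\geq-\eta,\qquad M_i(s)-s\geq-\eta,\qquad(1-L\eta)S>S_0.
\end{equation}
In particular $\eps_i\geq-\eta$ and $1-L\eta>0$. On $X\setminus D$ we define
\begin{equation}\label{eq:F}
F=\max_{\lambda>0}\Big\{1+\log\lambda-\lambda+\sum_{i=1}^L\big(f_i(\lambda r_i)-\lambda r_i\big)\Big\}.
\end{equation}

\begin{theorem}\label{th:smooth}
The function $F$ is smooth on $X\setminus D$, and
\[
\wt\omega=\omega+\frac{\sqrt{-1}}2\pt\ol\pt F
\]
extends to a K\"ahler form of class $C^\infty$ on $X$.
\end{theorem}

\begin{proof}
We regard the expression in braces as a function of $\log\lambda$. It tends to $-\infty$ at both ends, because $1+\sum\eps_i>0$. With $x_i=M_i(\lambda r_i)$ its critical points satisfy
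\[
\lambda=1+\sum(x_i-\lambda r_i)\geq1-L\eta.
\]
At such a point the second derivative equals
\[
-\lambda+\sum(\theta_i(x_i)-\lambda r_i)=-1-\sum(x_i-\theta_i(x_i))<0.
\]
So there is exactly one critical point, and it is a non-degenerate maximum. The same holds if some of the summands are omitted.

Let $p\in X$, and take a chart as in the definition of collars. For $i\notin I$ and $\lambda\geq1-L\eta$ we have $\lambda r_i>S_0$ near $p$. Hence the summands with $i\notin I$ can be omitted near $p$ without changing $F$. We assign the trivial profile to the coordinates $z_j$ with $j\notin I$, and substitute $\tau=\lambda/(1-|w|^2)$. Then $\wt\omega$ has the potential
\begin{equation}\label{eq:pot}
\varphi=\max_{\tau>0}\Big\{1+\log\tau-\tau+\sum_{j=1}^Nf_j(\tau|w_j|^2)\Big\}.
\end{equation}
By \eqref{eq:f} it differs by the function $\sum\eps_j\log|w_j|^2$, which is pluriharmonic off $D$, from
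\[
\psi=\max_{\tau>0}\Big\{1+\Big(1+\sum\eps_j\Big)\log\tau-\tau+\sum k_j\big(\tau^{1/\beta_j}|z_j|^2\big)\Big\}.
\]
This expression is also defined on $D$. From now on we write
\[
x_j=M_j(\tau|w_j|^2),\qquad\theta_j=\theta_j(x_j),\qquad\rho=1+\sum(x_j-\theta_j)>0.
\]
The critical point is given by $\tau=1+\sum x_j$, and the second derivative with respect to $\log\tau$ at this point is $-\rho$. As before the critical point is unique, also on $D$. By the implicit function theorem, $\tau$ and $\psi$ are smooth functions of $|z_1|^2,\ldots,|z_N|^2$.

It remains to prove positivity. Where all $w_j\neq0$ we use the holomorphic coordinates $\log w_j$, and we set $s_j=\log|w_j|^2$. From \eqref{eq:pot} we get $\pt\varphi/\pt s_j=x_j$. Furthermore
\[
dx_j=\theta_j\,(ds_j+d\log\tau),\qquad d\tau=\sum dx_j,
\]
so that $\rho\,d\log\tau=\sum\theta_j\,ds_j$. The metric tensor is therefore
\begin{equation}\label{eq:H}
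H_{ij}=\frac{\pt x_i}{\pt s_j}=\theta_i\delta_{ij}+\frac{\theta_i\theta_j}\rho,
\end{equation}
which is positive definite.

Now consider a point where $z_j=0$ exactly for $j\in J$. Since $\psi$ depends only on the $|z_j|^2$, its complex Hessian splits into two blocks. The block for $J$ is diagonal with entries $\tau^{1/\beta_j}k_j'(0)>0$. By continuity the other block is the submatrix of \eqref{eq:H} with $i,j\notin J$. It is positive definite, as $\theta_j>0$ for these indices.
\end{proof}

\section{Curvature of the modified metric}\label{se:curv}

We keep the notation of the last proof, and write $\theta_j',\theta_j''$ for the derivatives of the profiles at $x_j$. Where all $w_j\neq0$ we introduce the $(1,0)$-forms
\[
\alpha_j=\sqrt{\theta_j}\,(d\log w_j+\pt\log\tau)=\pt x_j/\sqrt{\theta_j}.
\]
They form a coframe by \eqref{eq:H}.

\begin{proposition}\label{pr:curv}
The metric of $\wt\omega$ is
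\[
g=\sum|\alpha_j|^2-\frac1\tau\Big|\sum\sqrt{\theta_j}\,\alpha_j\Big|^2.
\]
In terms of the hermitian form
\begin{equation}\label{eq:b}
b=g+\sum(\theta_j'-1)|\alpha_j|^2
\end{equation}
its curvature tensor is given by
\begin{equation}\label{eq:curv}
-R_{i\ol\jmath k\ol l}=\frac1\rho\big(b_{i\ol\jmath}b_{k\ol l}+b_{i\ol l}b_{k\ol\jmath}\big)+\sum_m\theta_m''\,(\alpha_m)_i\ol{(\alpha_m)_j}(\alpha_m)_k\ol{(\alpha_m)_l}.
\end{equation}
\end{proposition}

\begin{proof}
We compute in the coordinates $\log w_j$. Put $y_i=\theta_i/\rho$ and $\ell_{mi}=\delta_{mi}+y_i$. Since $\tau=\rho+\sum\theta_m$, we have
\[
(\alpha_m)_i=\sqrt{\theta_m}\,\ell_{mi},\qquad H_{im}=\theta_m\ell_{mi},\qquad\sum_m\theta_m\ell_{mi}=\tau y_i.
\]
Hence $\sum_m\theta_m\ell_{mi}\ell_{mj}=H_{ij}+\tau y_iy_j$, which is the formula for $g$.

The potential depends only on the $s_j$, and $\pt/\pt s_l=\sum_nH_{ln}\,\pt/\pt x_n$. The Christoffel symbols are thus
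\[
\Gamma^m_{ik}=\sum_l(H^{-1})_{ml}\frac{\pt^3\varphi}{\pt s_i\pt s_k\pt s_l}=\frac{\pt H_{ik}}{\pt x_m},
\]
and
\begin{equation}\label{eq:abreu}
-R_{i\ol\jmath k\ol l}=\sum_{m,n}H_{jm}H_{ln}\frac{\pt^2H_{ik}}{\pt x_m\pt x_n}.
\end{equation}
We have $\pt\rho/\pt x_m=1-\theta_m'$. Let
\[
B_{im}=\frac{\pt\theta_i}{\pt x_m}-y_i\frac{\pt\rho}{\pt x_m}=\theta_m'\ell_{mi}-y_i.
\]
Differentiating \eqref{eq:H} twice gives
\[
\frac{\pt^2H_{ik}}{\pt x_m\pt x_n}=\delta_{mn}\theta_m''\ell_{mi}\ell_{mk}+\frac1\rho(B_{im}B_{kn}+B_{in}B_{km}).
\]
Finally
\[
\sum_mB_{im}H_{jm}=\sum_m\theta_m'\theta_m\ell_{mi}\ell_{mj}-\tau y_iy_j=b_{i\ol\jmath}.
\]
Substituting the last two equations into \eqref{eq:abreu} we obtain \eqref{eq:curv}.
\end{proof}

Let $v$ be the column vector with entries $\sqrt{\theta_j}$. With respect to the coframe $\alpha_j$ we have the matrices
\begin{equation}\label{eq:matrix}
g={\bf 1}-\frac{vv^t}\tau,\qquad g^{-1}={\bf 1}+\frac{vv^t}\rho,\qquad b=\diag(\theta_j')-\frac{vv^t}\tau.
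\end{equation}
These matrices and the coefficients of \eqref{eq:curv} in this coframe are continuous functions of $x\in\prod[\eps_j,\infty)$, and $g$ is positive definite for all such $x$. By continuity they compute the smallest eigenvalue of $Q$ with respect to $g$ also at the points where some $w_j$ vanish. The estimates below hold for all these $x$, so that such points need no separate treatment.

Suppose that $b$ is positive definite. In a $b$-orthonormal basis we set
\[
\|\xi\|^2=\tr(\xi^2)+(\tr\xi)^2.
\]
Let $|\alpha_j|_b$ be the norm of the covector $\alpha_j$ with respect to $b$, and let $E_j$ be the orthogonal projection of rank one determined by $\alpha_j$. Then \eqref{eq:curv} reads
\begin{equation}\label{eq:Q}
\rho\,Q(\xi)=\|\xi\|^2+\sum_j\rho\,\theta_j''\,|\alpha_j|_b^4\,\big(\tr(E_j\xi)\big)^2.
\end{equation}

We first treat large angles, where convex profiles can be used.

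\begin{theorem}\label{th:large}
If a compact complex manifold has a conical ball metric with all angles at least $2\pi$, then it has a K\"ahler metric of very strongly negative curvature.
\end{theorem}

\begin{proof}
For each $i$ take a smooth convex function on $\R$ which equals $x$ for $x\geq1$ and has slope $1/\beta_i$ for $x\leq1/2$. Its zero is at most $0$, and to the right of this zero it is a profile for $\beta_i$. We replace it by $\delta\,\theta_i(x/\delta)$ with a small $\delta>0$. The width is now $\delta$, and both $x-\theta_i(x)$ and $M_i(s)-s$ are $O(\delta)$. So for small $\delta$ condition \eqref{eq:eta} holds with the collars of Lemma~\ref{le:cover}, and $\rho\geq1/2$.

At a given point let $J$ be the set of $j$ with $\theta_j'<1$. For $j\in J$ we have $\theta_j\leq\delta$. By \eqref{eq:matrix} the Gram matrix of the $\alpha_j$, $j\in J$, with respect to $g$ has largest eigenvalue at most $1+2N\delta$. Thus
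\[
\sum_{j\in J}|\alpha_j|^2\leq(1+2N\delta)\,g.
\]
With $\beta=\max\beta_i$ it follows from \eqref{eq:b} that
\[
b\geq\big(1-(1-1/\beta)(1+2N\delta)\big)\,g,
\]
which is positive for small $\delta$. As all $\theta_j''\geq0$, the claim follows from \eqref{eq:Q}.
\end{proof}

For $\beta<1$ the slope of a profile has to decrease from $1/\beta$ to $1$. The sum in \eqref{eq:Q} then has the wrong sign, and we need to control the rate of decrease.

\begin{lemma}\label{le:profile}
Let $c>0$, $S>0$ and
\begin{equation}\label{eq:range}
1<\frac1\beta<1+c\int_1^{1+S}u^{c-2}\,du.
\end{equation}
Then there is a profile for $\beta$ of width less than $S$ such that
\begin{equation}\label{eq:prof1}
\theta'\geq1,\qquad0\leq x-\theta\leq\eps,\qquad M(s)\geq s,\qquad1+\eps\leq\beta(1+S)^c,
\end{equation}
and
\begin{equation}\label{eq:prof2}
0\leq-\theta''\leq\frac c{1+x-\theta}\Big(\theta'-\frac\theta{1+x}\Big)^2.
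\end{equation}
\end{lemma}

\begin{proof}
We parametrize the graph of $\theta$ by $\sigma=\theta/(1+x)\in[0,1)$. Let $\sigma_0=S/(1+S)$, and let $\gamma:[0,1)\to[0,c]$ be a smooth function with support in $[0,\sigma_0)$. We define
\[
m(\sigma)=\exp\int_\sigma^1\frac{\gamma(u)}{1-u}\,du,\qquad\frac1{1+x}=\int_\sigma^1\frac{du}{m(u)},\qquad\theta=\sigma(1+x).
\]
Then $dx/d\sigma=(1+x)^2/m>0$. To the right of the support of $\gamma$ we have $m=1$ and $\theta=x=\sigma/(1-\sigma)$. So $\theta$ is a profile of width less than $S$, and $\eps$ is the value of $x$ at $\sigma=0$. Differentiation gives
\[
\theta'=\sigma+\frac m{1+x},\qquad\theta''=\frac m{(1+x)^3}\frac{dm}{d\sigma}=-\frac{\gamma\,m^2}{(1-\sigma)(1+x)^3}.
\]
Since $(1-\sigma)(1+x)=1+x-\theta$, this proves \eqref{eq:prof2}.

By concavity $\theta'\geq1$, so $x-\theta$ decreases from $\eps$ to $0$. Hence $d\log M/d\log s=\theta/x\leq1$. As $M(s)=s$ for large $s$, this gives $M(s)\geq s$. Moreover
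\[
(1+\eps)\,\theta'(\eps)=m(0)\leq(1-\sigma_0)^{-c}=(1+S)^c.
\]

It remains to achieve $\theta'(\eps)=1/\beta$. The slope $\theta'(\eps)=m(0)\int_0^1du/m(u)$ depends continuously on $\gamma\in L^1([0,\sigma_0])$. It equals $1$ for $\gamma=0$. If $\gamma$ is the constant $c$ on $[0,\sigma_0]$, then $m=((1+S)(1-\sigma))^c$ on this interval, and the slope is
\[
(1+S)^{c-1}+\int_{1/(1+S)}^1u^{-c}\,du=1+c\int_1^{1+S}u^{c-2}\,du.
\]
By \eqref{eq:range} some smooth $\gamma$ as above gives a slope larger than $1/\beta$. A suitable multiple $t\gamma$ with $0<t<1$ then gives the slope $1/\beta$.
\end{proof}

\begin{theorem}\label{th:small}
Let $X$ be a compact complex manifold of dimension $N$ with a conical ball metric whose angles all equal $2\pi\beta<2\pi$, and which has collars of size $S$. Assume that either
\begin{itemize}
\item[(i)] $D=D_1$ is smooth and $1/\beta<1+\log(1+S)$, or
\item[(ii)] $N=2$, $\beta=4/5$ and $S=(\sqrt5-1)/4$.
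\end{itemize}
Then $X$ has a K\"ahler metric of very strongly negative curvature.
\end{theorem}

\begin{proof}
In case (i) condition \eqref{eq:range} holds with $c=1$. In case (ii) we take $c=24/25$. We have
\[
e^{5/19}=1.301\ldots<1+S=1.309\ldots<\frac{25}{19}=1.315\ldots
\]
Since $(96/95)^{25}<e^{5/19}$, it follows that $(1+S)^{-1/25}<95/96$. The right-hand side of \eqref{eq:range} is therefore
\[
1+24\big(1-(1+S)^{-1/25}\big)>\frac54.
\]
So Lemma~\ref{le:profile} applies in this case too, and it yields
\begin{equation}\label{eq:num}
c\,(1+\eps)\leq\frac{24}{25}\cdot\frac45\cdot\frac{95}{96}\,(1+S)=\frac{19}{25}\,(1+S)<1.
\end{equation}

In both cases we use the profile of Lemma~\ref{le:profile} for all $D_i$. Then \eqref{eq:eta} holds with $\eta=0$, and Theorem~\ref{th:smooth} gives a K\"ahler metric. By \eqref{eq:b} we have
\[
b\geq g+(\theta_j'-1)|\alpha_j|^2\geq g
\]
for each $j$. By \eqref{eq:matrix} the squared norm of $\alpha_j$ with respect to $g$ is $1+\theta_j/\rho$. Adding $t|\alpha|^2$ to a positive hermitian form adds $t$ to the inverse of the squared norm of $\alpha$. Hence
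\[
|\alpha_j|_b^{-2}\geq\frac\rho{\rho+\theta_j}+\theta_j'-1=\theta_j'-\frac{\theta_j}{\rho+\theta_j}\geq\theta_j'-\frac{\theta_j}{1+x_j}>0,
\]
where we used $\rho\geq1+x_j-\theta_j$. Together with \eqref{eq:Q} and \eqref{eq:prof2} this shows
\begin{equation}\label{eq:est}
\rho\,Q(\xi)\geq\|\xi\|^2-\sum_{j:\ \theta_j''\neq0}\frac{c\,\rho}{1+x_j-\theta_j}\,\big(\tr(E_j\xi)\big)^2.
\end{equation}

With respect to the inner product of $\|\cdot\|$, the functional $\xi\mapsto\tr(E_j\xi)$ is represented by $E_j-\frac1{N+1}{\bf 1}$. So the Gram matrix of these functionals has the entries
\begin{equation}\label{eq:gram}
\tr(E_iE_j)-\frac1{N+1}.
\end{equation}
In particular $(\tr(E_j\xi))^2\leq\frac N{N+1}\|\xi\|^2$.

In case (i) at most one profile in a chart is nontrivial, and for this one $\rho=1+x_j-\theta_j$. Thus $\rho\,Q(\xi)\geq\|\xi\|^2/(N+1)$.

In case (ii) we have $\rho\leq(1+x_j-\theta_j)(1+\eps)$ by \eqref{eq:prof1}. So the coefficients in \eqref{eq:est} are at most $c(1+\eps)$. In view of \eqref{eq:num} it is sufficient to show that
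\begin{equation}\label{eq:bessel}
\sum_{j:\ \theta_j''\neq0}\big(\tr(E_j\xi)\big)^2\leq\|\xi\|^2.
\end{equation}
We already know this if there is at most one term. If there are two, then $\theta_j\leq x_j<S$ for $j=1,2$. In the matrix $b$ of \eqref{eq:matrix} we have $b_{12}^2=\theta_1\theta_2/\tau^2$ and $b_{jj}\geq1-\theta_j/\tau\geq1/\tau$. The Gram matrix of $\alpha_1,\alpha_2$ is the inverse of this $2\times2$ matrix, so that
\[
\kappa:=\tr(E_1E_2)=\frac{b_{12}^2}{b_{11}b_{22}}\leq\theta_1\theta_2<S^2<\frac23.
\]
The matrix \eqref{eq:gram} has the eigenvalues $1-\kappa$ and $\frac13+\kappa$. Both are at most one, which proves \eqref{eq:bessel}.\end{proof}

\section{Hirzebruch-Kummer coverings}

We first make use of the freedom to choose the weights.

\begin{theorem}\label{th:weights}
Let $X\to\ol{\mathcal M}_{0,5}$ be a covering with orders $n_{ij}$ along the curves $D_{ij}$. Suppose that there are admissible real weights with
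\[
n_{ij}(1-a_i-a_j)\geq1\quad\text{for all } i\neq j.
\]
Then $X$ has a K\"ahler metric of very strongly negative curvature.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:dm} and Lemma~\ref{le:cover}, the pull-back of $\omega_\A$ satisfies the hypothesis of Theorem~\ref{th:large}.
\end{proof}

\begin{theorem}\label{th:main}
For every $n\geq4$ the surface $HK_{CQ}(n)$ has a K\"ahler metric of very strongly negative curvature. For $n\leq3$ it has no K\"ahler metric of negative sectional curvature.
\end{theorem}

\begin{proof}
Let all weights be equal to $2/5$. By Theorem~\ref{th:dm}, Proposition~\ref{pr:collar} and Lemma~\ref{le:cover}, the form $\omega_\A$ pulls back to a conical ball metric with angles $2\pi n/5$ and collars of size $(\sqrt5-1)/4$. For $n\geq5$ we apply Theorem~\ref{th:large}, and for $n=4$ we apply Theorem~\ref{th:small}(ii).

A component of the preimage of $D_{ij}$ is a smooth Galois covering of $\PP^1$, branched with order $n$ over three points. Its Euler characteristic is a positive multiple of $3/n-1$. For $n\leq3$ the curve is rational or elliptic. By the Gauss equation and the Gauss-Bonnet theorem this excludes even negative holomorphic sectional curvature.
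\end{proof}

\begin{corollary}\label{co:main}
Let $X$ be a finite unramified covering of $HK_{CQ}(n)$, where $n\geq4$.
\begin{itemize}
\item[(i)] The universal covering of $X$ is Stein and diffeomorphic to $\R^4$. In particular $X$ is aspherical.
\item[(ii)] $H^1(X,T_X)=0$.
\item[(iii)] A compact K\"ahler manifold which is homotopy equivalent to $X$ is biholomorphic to $X$ or to its complex conjugate.
\end{itemize}
\end{corollary}

\begin{proof}
The metric lifts to $X$. Statement (i) follows from the Cartan-Hadamard theorem and from Wu's theorem that complete, simply connected K\"ahler manifolds of nonpositive sectional curvature are Stein \cite{GW}. The cotangent bundle is Nakano positive, so that $H^1(X,K_X\otimes T_X^*)=0$ by Nakano's vanishing theorem. Serre duality gives (ii). Statement (iii) is Siu's rigidity theorem \cite{Si}, which holds for all compact K\"ahler manifolds of strongly negative curvature and dimension at least two.
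\end{proof}

For $X=HK_{CQ}(n)$ itself, statement (ii) is the theorem of Bauer and Catanese quoted in the introduction.

\begin{corollary}
For every $n\geq4$, the quotient of the mapping class group of the five-punctured sphere by the $n$-th powers of all Dehn twists is Gromov hyperbolic with boundary $S^3$.
\end{corollary}

\begin{proof}
The Dehn twists are the meridians of the curves $D_{ij}$ in the pure mapping class group $\pi_1(\mathcal M_{0,5})$. Their $n$-th powers are the meridians of the ramification curves in $HK_{CQ}(n)$. Hence $\pi_1(HK_{CQ}(n))$ is a subgroup of finite index in the quotient, and it is the fundamental group of a closed negatively curved $4$-manifold.
\end{proof}

Hyperbolicity of these groups for suitable large exponents was proved by Dahmani, Hagen and Sisto \cite{DHS}.

We turn to other arrangements. The Ceva arrangement of order $m$ consists of the $3m$ lines
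\[
(v_1^m-v_2^m)(v_2^m-v_3^m)(v_3^m-v_1^m)=0.
\]
The Hesse arrangement consists of the twelve lines joining the flexes of a smooth cubic.

\begin{corollary}
Let $\mathcal C$ be a Ceva arrangement of order $m\geq3$ and $n\geq5$, or let $\mathcal C$ be the Hesse arrangement and $n\geq3$. Then $HK_{\mathcal C}(n)$ has a K\"ahler metric of very strongly negative curvature, and the conclusions of Corollary~\ref{co:main} hold for its finite unramified coverings.
\end{corollary}

\begin{proof}
In both cases $HK_{\mathcal C}(n)$ is a covering of the blown up plane with order $n$ along the lines and the exceptional curves \cite{Hi}.

In the Ceva case the map $u_i=v_i^m$ extends to a covering of $\ol{\mathcal M}_{0,5}$ by the blown up plane. It has order $m$ along $D_{i4}$ and $D_{i5}$, $i\leq3$, and is unramified elsewhere. For $i,j\leq3$ the composite covering thus has the orders $n,n,m,mn$ along $D_{ij},D_{45},D_{i4},D_{i5}$ respectively. For the admissible weights $\frac1{15}(6,6,6,4,8)$ the corresponding numbers $\beta$ are $\frac15,\frac15,\frac13,\frac1{15}$. So Theorem~\ref{th:weights} applies.

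For the Hesse arrangement, $HK_{\mathcal C}(3)$ is a ball quotient \cite{Hi}. In ball coordinates centered at any point, the stabilizer in the Galois group is a unitary group. It is generated by at most two commuting reflections of order three, which we may take to be diagonal. Hence the metric descends to a conical ball metric on the blown up plane with angles $2\pi/3$. Now Lemma~\ref{le:cover} and Theorem~\ref{th:large} apply.
\end{proof}

\section{Quotients by reflections in higher dimensions}

Let $N\geq2$, and consider on $V=\Z[\zeta]^{N+1}$ the unimodular hermitian form
\[
\langle Z,Z\rangle=-\nu|Z_0|^2+|Z_1|^2+\ldots+|Z_N|^2.
\]
It has signature $(N,1)$, and its Galois conjugate is positive definite. So its unitary group $\Gamma$ over $\Z[\zeta]$ is a cocompact lattice in $U(N,1)$. The principal congruence subgroup $\Gamma(10)$ is torsion free, since the level has two different prime factors. The reflection $\iota$ which changes the sign of $Z_1$ acts on the compact ball quotient $X'=\Gamma(10)\backslash\B^N$.

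\begin{theorem}\label{th:quot}
The quotient $X=X'/\iota$ is a manifold and has a K\"ahler metric of very strongly negative curvature. It is not homotopy equivalent to a compact ball quotient.
\end{theorem}

\begin{proof}
Suppose that $\gamma\in\iota\,\Gamma(10)$ has a fixed point in the ball. Then $\gamma^2\in\Gamma(10)$ has finite order, so that $\gamma^2=1$. The orthogonal projection $P=(1-\gamma)/2$ preserves $V$ and is congruent to $(1-\iota)/2$ modulo $5$. In particular it has rank one. As $\Z[\zeta]$ is a principal ideal domain, $PV$ is generated by a vector $u$.

We claim that $u$ is positive. Since $PV$ is an orthogonal summand of a unimodular lattice, $\langle u,u\rangle$ is a unit of $\Z[\nu]$. Its Galois conjugate is positive, so $\langle u,u\rangle=(-\nu)^k$ for an integer $k$. Modulo the prime $1-\zeta$ all coordinates of $u=Pu$ except $u_1$ vanish. Hence $\langle u,u\rangle$ reduces to a square in $\mathbb F_5$. But $-\nu=\zeta^2+\zeta^3$ reduces to $2$, which is not a square. So $k$ is even, and the claim follows. Thus $\gamma$ is the reflection of order two in a hyperplane.

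For two distinct mirrors of this kind, $t=\tr(P_1P_2)\in\Z[\nu]$ satisfies
\[
t\geq0,\qquad0\leq t'<1,\qquad t\equiv1\pmod5.
\]
The norm $(t-1)(t'-1)$ is a nonzero multiple of $25$, and therefore $t\geq26$. Stabilizers in $\Gamma(10)\cup\iota\,\Gamma(10)$ have order at most two, so Lemma~\ref{le:mirror} applies with one family of mirrors and $\cosh d=5$. It shows that $X$ has a conical ball metric with angle $\pi$ along a smooth nonempty divisor $D$, and with collars of size $2$. Since $2<1+\log3$, Theorem~\ref{th:small}(i) gives the metric.

By Siu's rigidity theorem it remains to show that $X$ is not itself a ball quotient. On a ball quotient the class $2(N+1)c_2-Nc_1^2$ vanishes in real cohomology. Let $D'\subset X'$ be the fixed divisor, which is totally geodesic and isomorphic to $D$.

If $N=2$, put $e=-\chi(D)>0$. Then $D'^2=-e/2$ and $K_{X'}D'=3e/2$. From
\[
2c_1^2(X)=(K_{X'}-D')^2,\qquad2c_2(X)=c_2(X')-e
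\]
we get $3c_2(X)-c_1^2(X)=e/4\neq0$.

If $N\geq3$, let $h$ be the restriction of $c_1(K_{X'})/(N+1)$ to $D'$. Then $c(T_D)=(1-h)^N$, and the normal bundle of $D'$ has first Chern class $-h$. The normal bundle of $D$ is its square, so that $c(T_X|_D)=(1-h)^N(1-2h)$. The class $2(N+1)c_2(X)-Nc_1^2(X)$ thus restricts to $-Nh^2$ on $D$. This is not zero, because $h$ is a K\"ahler class and $\dim D\geq2$.
\end{proof}

\begin{thebibliography}{BGL}

\bibitem[Ab]{Ab} Abreu, M.: K\"ahler geometry of toric varieties and extremal metrics. Internat. J. Math. 9 (1998).

\bibitem[BC]{BC} Bauer, I., Catanese, F.: On rigid compact complex surfaces and manifolds. Adv. Math. 333 (2018); arXiv:1609.08128.

\bibitem[BGL]{BGL} Burns, D., Guillemin, V., Lerman, E.: K\"ahler cuts. Preprint (2002).

\bibitem[CD]{CD} Charney, R., Davis, M.: Singular metrics of nonpositive curvature on branched covers of Riemannian manifolds. Amer. J. Math. 115 (1993).

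\bibitem[DHS]{DHS} Dahmani, F., Hagen, M., Sisto, A.: Dehn filling Dehn twists. Proc. Roy. Soc. Edinburgh Sect. A 151 (2021).

\bibitem[DM]{DM} Deligne, P., Mostow, G.D.: Monodromy of hypergeometric functions and non-lattice integral monodromy. Publ. Math. IH\'ES 63 (1986).

\bibitem[De]{De} Deraux, M.: A negatively curved K\"ahler threefold not covered by the ball. Invent. Math. 160 (2005).

\bibitem[GW]{GW} Greene, R.E., Wu, H.: Function theory on manifolds which possess a pole. Lecture Notes in Math. 699, Springer (1979).

\bibitem[GT]{GT} Gromov, M., Thurston, W.: Pinching constants for hyperbolic manifolds. Invent. Math. 89 (1987).

\bibitem[GH]{GH} Guenancia, H., Hamenst\"adt, U.: K\"ahler-Einstein metrics of negative curvature. arXiv:2503.02838.

\bibitem[Gu]{Gu} Guillemin, V.: Kaehler structures on toric varieties. J. Differential Geom. 40 (1994).

\bibitem[Hi]{Hi} Hirzebruch, F.: Arrangements of lines and algebraic surfaces. In: Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser (1983).

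\bibitem[HS]{HS} Hummel, C., Schroeder, V.: Cusp closing in rank one symmetric spaces. Invent. Math. 123 (1996).

\bibitem[Mc]{Mc} McMullen, C.T.: Braid groups and Hodge theory. Math. Ann. 355 (2013).

\bibitem[MS]{MS} Mostow, G.D., Siu, Y.-T.: A compact K\"ahler surface of negative curvature not covered by the ball. Ann. of Math. 112 (1980).

\bibitem[Pa]{Pa} Panov, D.: Complex surfaces with CAT(0) metrics. Geom. Funct. Anal. 21 (2011); arXiv:1010.1448.

\bibitem[ST]{ST} Schumacher, G., Trapani, S.: Weil-Petersson geometry for families of hyperbolic conical Riemann surfaces. Michigan Math. J. 60 (2011); arXiv:0809.0058.

\bibitem[Si]{Si} Siu, Y.-T.: The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds. Ann. of Math. 112 (1980).

\bibitem[StT]{StT} Stover, M., Toledo, D.: Residual finiteness for central extensions of arithmetic lattices in $PU(n,1)$. Pure Appl. Math. Q. 18 (2022).

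\bibitem[Th]{Th} Thurston, W.P.: Shapes of polyhedra and triangulations of the sphere. Geom. Topol. Monogr. 1 (1998).

\bibitem[Z1]{Z1} Zheng, F.: Examples of non-positively curved K\"ahler manifolds. Comm. Anal. Geom. 4 (1996).

\bibitem[Z2]{Z2} Zheng, F.: Hirzebruch-Kato surfaces, Deligne-Mostow's construction, and new examples of negatively curved compact K\"ahler surfaces. Comm. Anal. Geom. 7 (1999).

\end{thebibliography}

\end{document}
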